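\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,hyperref}
\numberwithin{equation}{section}
\def\vU{\vec{U}}\def\vB{\vec{B}}\def\vu{\vec{u}}\def\vb{\vec{b}}
\def\va{\vec{a}}\def\vv{\vec{v}}\def\vV{\vec{V}}\def\vj{\vec{\jmath}}
\def\vn{\vec{\nabla}}\def\R{\mathbb{R}^{3}}\def\ep{\varepsilon}
\def\Re{\operatorname{Re}}\def\div{\operatorname{div}}
\newtheorem{Definition}{Definition}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemme}{Lemma}[section]
\newtheorem{Theoreme}{Theorem}

\title{\bf Spontaneous dynamo and non-uniqueness\\ for the dissipative solutions of the MHD equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the viscous and resistive incompressible MHD equations in $\R$, with no external force, can create a magnetic field when there is none initially. For every viscosity and every resistivity there is a compactly supported initial velocity, smooth outside the origin and bounded by $C/|x|$, which together with the zero magnetic field gives rise to a continuum of dissipative Leray solutions with non-zero magnetic field. On an initial time interval these solutions are smooth and satisfy the energy equality. Initial velocities with this property are dense in the energy space. The main step is the construction of a self-similar solution of the unforced Navier--Stokes equations which acts as a dynamo. The proof uses no computer assistance.\\

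\noindent\textbf{Keywords:} MHD equations; dissipative solutions; non-uniqueness; dynamo; self-similar solutions.\\
\textbf{MSC2020:} 76W05; 35Q35; 35A02; 76E25.
\end{abstract}

\section{Introduction}
This article is concerned with the Cauchy problem in $\R$ for the unforced magnetohydrodynamic (MHD) equations
\begin{equation}\label{MHD}
\begin{cases}
\partial_t\vU=\nu\Delta\vU-(\vU\cdot\vn)\vU+(\vB\cdot\vn)\vB-\vn P,\qquad \div\vU=0,\\[1mm]
\partial_t\vB=\eta\Delta\vB-(\vU\cdot\vn)\vB+(\vB\cdot\vn)\vU,\qquad \div\vB=0,\\[1mm]
\vU(0,\cdot)=\vU_0,\qquad \vB(0,\cdot)=\vB_0.
\end{cases}
\end{equation}
Here $\vU$ is the velocity, $\vB$ the magnetic field, $P$ the pressure, and $\nu,\eta>0$ are the viscosity and the resistivity. A \emph{Leray solution} is a weak solution in $L^\infty_tL^2_x\cap L^2_t\dot H^1_x$ which attains its data in $L^2$ and satisfies
\begin{equation}\label{Energy}
\|\vU(t)\|_{L^2}^2+\|\vB(t)\|_{L^2}^2+2\int_0^t\nu\|\vn\otimes\vU\|_{L^2}^2+\eta\|\vn\otimes\vB\|_{L^2}^2\,dt'\leq\|\vU_0\|_{L^2}^2+\|\vB_0\|_{L^2}^2 .
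\end{equation}
Such solutions exist for all divergence-free data in $L^2$, see \cite{DL,ST}. Following Duchon and Robert \cite{DR}, Chamorro and He \cite{CH} call a solution \emph{dissipative} if
\begin{equation}\label{DefM}
\begin{split}
M=&-\partial_t(|\vU|^2+|\vB|^2)+\Delta(\nu|\vU|^2+\eta|\vB|^2)-2\nu|\vn\otimes\vU|^2-2\eta|\vn\otimes\vB|^2\\
&-\div\big((|\vU|^2+|\vB|^2+2P)\vU\big)+2\div\big((\vU\cdot\vB)\vB\big)
\end{split}
\end{equation}
is a non-negative measure. They give a meaning to $\div(P\vU)$ when $P$ is only a distribution. Our pressures will belong to $L^{3/2}_{loc}$, so our dissipative solutions are also \emph{suitable} in the sense of \cite{CKN,HX}. The interest of this class comes from the following result.

\begin{Theoreme}[Partial regularity, \cite{HX,CH}]\label{TeoCH}
Let $\nu=\eta=1$. There is $\epsilon^*>0$ such that a dissipative solution is bounded near every point $(t_0,x_0)$, $t_0>0$, at which
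$$\limsup_{r\to0}\frac1r\iint_{]t_0-r^2,t_0+r^2[\times B(x_0,r)}|\vn\otimes\vU|^2+|\vn\otimes\vB|^2\,dx\,dt<\epsilon^*.$$
\end{Theoreme}

The condition $M\geq0$ thus plays the part of an entropy condition, and one would like to know whether it determines the flow. The simplest test which is specific to MHD is the case $\vB_0=0$. The equation for $\vB$ is linear and homogeneous, and it is a basic principle of dynamo theory that a flow can amplify a seed field but cannot create one. If $\vU_0\in L^2\cap L^3$ this is true for a short time, by weak--strong uniqueness with respect to Kato's solution \cite{Kato} of the Navier--Stokes equations. We show that it is false for dissipative solutions of finite energy.\\

Let us first recall what is known about non-uniqueness. For the Navier--Stokes equations, Jia and \v{S}ver\'ak \cite{JS1,JS2} constructed large self-similar solutions and showed that a spectral instability of one of them would imply non-uniqueness of Leray solutions. Numerical evidence was given in \cite{GS}. Albritton, Bru\'e and Colombo \cite{ABC} carried out this program with an external force, which allows the unstable profile to be chosen freely; a forced result for MHD is in \cite{WXZ}. Without force, Hou, Wang and Yang \cite{HWY} have given a computer-assisted proof. Their solutions also solve (\ref{MHD}), with $\vB\equiv0$. Non-uniqueness with an active magnetic field is also known for (\ref{MHD}) outside the Leray class, see \cite{LZZ,Dai}.

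On the side of dynamo theory, helical flows are known to amplify magnetic fields since Ponomarenko \cite{Po}. See \cite{Gi} for the asymptotic theory and \cite{GR,NV} for rigorous results. These works concern the growth of a non-zero seed. Our main result is the following.

\begin{Theoreme}[Spontaneous dynamo]\label{TeoMain}
Let $\nu,\eta>0$ and $N\geq1$. There exists an axisymmetric divergence-free field $\va\in\mathcal C^\infty(\R\setminus\{0\})$, homogeneous of degree $-1$, with the following property. Let $\vU_0\in L^2(\R)$ be divergence free with $\vU_0-\va\in L^4(\R)$, and let $\vB_0=0$. Then there are $T>0$ and a family $(\vU^\kappa,P^\kappa,\vB^\kappa)$, $\kappa\in[-1,1]$, of global dissipative Leray solutions of (\ref{MHD}), all with the data $(\vU_0,0)$, such that:
\begin{itemize}
\item[1)] they are smooth on $]0,T]\times\R$, they belong to $\mathcal C([0,T],L^2)$, and (\ref{Energy}) is an equality for $t\leq T$;
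\item[2)] for $0<t\leq T$ we have
$$t^{1/8}\|\vU^\kappa(t)\|_{L^4}+t^{1/2}\|\vU^\kappa(t)\|_{L^\infty}\leq C,\qquad\|\vB^\kappa(t)\|_{L^2\cap L^\infty}\leq Ct^N;$$
\item[3)] $\vB^0=0$ on $[0,T]$, whereas $\vB^\kappa(t)\neq0$ for all $\kappa\neq0$ and $0<t\leq T$. The fields $\vB^\kappa(T)$ are pairwise distinct.
\end{itemize}
For any divergence-free $\vB_0\in L^2\cap L^4$, the data $(\vU_0,\vB_0)$ also have a continuum of global dissipative Leray solutions which satisfy 1) and have distinct magnetic fields.
\end{Theoreme}

We make three comments. First, a divergence-free truncation $\va_c$ of $\va$ is an admissible $\vU_0$. It is compactly supported, smooth outside the origin and bounded by $C/|x|$. The sum of $\va_c$ and any divergence-free test field is also admissible. Hence the velocities which create a magnetic field are dense among the divergence-free fields of $L^2$.

Second, the theorem is sharp in terms of scaling. The field $\va_c$ belongs to $L^{3,\infty}$, and the conclusion is false for data in $L^3$. By \emph{2)}, the solutions belong on $]0,T[$ to the parabolic Morrey space $\mathcal M^{4,5}_{t,x}$, which is the scale-invariant endpoint of the spaces $\mathcal M^{p,q}_{t,x}$, $q>5$, used in \cite{CH}.

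Third, $M=0$ for $0<t<T$, so no strengthening of the local energy inequality can single out one of these solutions. On the other hand our data are singular at one point, and we make no claim about smooth data.\\

Theorem \ref{TeoMain} rests on a spectral result. For a divergence-free field $\vu=\vu(y)$, the induction operator in similarity variables is
\begin{equation}\label{DefL}
\mathcal L_{\vu}\,\vb=\eta\Delta\vb+\tfrac12\vb+\tfrac12(y\cdot\vn)\vb-(\vu\cdot\vn)\vb+(\vb\cdot\vn)\vu .
\end{equation}

\begin{Theoreme}[A self-similar dynamo]\label{TeoDynamo}
Let $\nu=1$, $\eta>0$ and $N\geq1$. There exists an axisymmetric self-similar solution $t^{-1/2}\vu(x/\sqrt t)$ of the unforced Navier--Stokes equations, in the sense of Definition \ref{DefSS} below, such that $\mathcal L_{\vu}$ has an eigenvalue $\lambda$ with $\Re\lambda>N$ and a divergence-free eigenfunction in $H^1(\R)$.
\end{Theoreme}

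The difficulty is that $\vu$ must be large and must solve the Navier--Stokes equations exactly. The general existence theorem of \cite{JS1} says too little about the shape of large profiles to locate any spectrum.\\

\textbf{Outline of the paper.} Section \ref{SecNot} contains the notation and divides the proof into four steps. These steps occupy Sections \ref{Sec1} to \ref{Sec4}. Two abstract lemmas are proved in the Appendix.

\section{Notation and strategy of the proof}\label{SecNot}
Replacing $(\vU,\vB)$ by $\nu^{-1}(\vU,\vB)(t/\nu,x)$, we assume that $\nu=1$. The resistivity $\eta>0$ is fixed and constants may depend on it. We write $\mathbb P$ for the Leray projector, and $\div(\vu\otimes\vb)=(\vu\cdot\vn)\vb$ when $\div\vu=0$.

\begin{Definition}\label{DefSS}
A \emph{self-similar flow} is a divergence-free field $\vu\in L^4(\R)$ such that $\vU=t^{-1/2}\vu(x/\sqrt t)$ satisfies
$$\vU(t)=e^{t\Delta}\va-\int_0^te^{(t-t')\Delta}\mathbb P\div(\vU\otimes\vU)\,dt'$$
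for a divergence-free field $\va\in\mathcal C^\infty(\R\setminus\{0\})$ which is homogeneous of degree $-1$.
\end{Definition}
By the $L^4$ theory of mild solutions \cite{Kato}, such a field $\vu$ is smooth and bounded with all its derivatives.\\

We write $y=(y_h,y_3)$ with $y_h=(r\cos\theta,r\sin\theta)$, and we set $s=r^2/4$ and $y^\perp=(-y_2,y_1,0)$. The subscript $h$ always refers to the two horizontal variables. On functions of $(r,y_3)$ we use
$$\Delta_5=\partial_r^2+\tfrac3r\partial_r+\partial_3^2,\qquad \mathcal D=\Delta_5+\tfrac12y\cdot\vn=s\partial_s^2+(2+s)\partial_s+\partial_3^2+\tfrac12y_3\partial_3 .$$
Thus $\Delta_5$ is the Laplacian of $\mathbb R^4\times\mathbb R$, and $\Delta(fy^\perp)=(\Delta_5f)y^\perp$. An axisymmetric divergence-free field has the form $\vu=\vu^{\,p}+\Omega y^\perp$, where $\vu^{\,p}$ has no swirl and $\vn\wedge\vu^{\,p}=qy^\perp$. Outside the axis, the equations of a self-similar flow read
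\begin{equation}\label{Profile}
-(\mathcal D+\tfrac32)q+\vu^{\,p}\cdot\vn q-\partial_3(\Omega^2)=0,\qquad
-(\mathcal D+1)\Omega+\vu^{\,p}\cdot\vn\Omega+\frac{2u^p_r}{r}\Omega=0 .
\end{equation}

We will use two abstract facts. The first belongs to Anselone's theory of collectively compact operators \cite{An}, and the second is due to J.-L. Lions \cite{Li}.

\begin{Lemme}\label{LemCC}
Let $K_n$ be linear operators on a separable complex Hilbert space such that $\{K_nf:\ n\geq1,\ \|f\|\leq1\}$ is relatively compact. Assume that there are a continuous linear form $\ell\neq0$ and $\mu\in\mathbb C$ such that $\mu\,\ell(K_nf)\to\ell(f)$ for all $f$. Then $\mu\ne0$ and, along a subsequence, $K_n$ has eigenvalues which converge to $1/\mu$.
\end{Lemme}

\begin{Lemme}\label{LemLions}
Let $X_0$ be a subspace of a real Hilbert space $X$. Let $\mathfrak b$ be a bilinear form on $X\times X_0$, continuous in its first argument, with $\mathfrak b(\phi,\phi)\geq c\|\phi\|^2$ on $X_0$. Then there is a linear map $\ell\mapsto f$ from $X^*$ to $X$, of norm at most $1/c$, such that $\mathfrak b(f,\phi)=\ell(\phi)$ for all $\phi\in X_0$.
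\end{Lemme}

The flow of Theorem \ref{TeoDynamo} is a long jet of very large speed $W$, carrying a swirl which varies along the axis on the length $W$. The proof goes as follows.
\begin{itemize}
\item {\bf Step 1.} In the variable $z=y_3/W$ and in the limit $W\to\infty$, the swirl solves a linear equation and has two free parameters. We show that the limit flow is a dynamo for some values of these parameters. We first give one parameter a complex value, which confines the eigenfunction near the axis. We then return to real values by subharmonicity, in the spirit of Herman \cite{He}.
\item {\bf Step 2.} We construct exact self-similar flows close to the limit flow. They are large and vary slowly in one direction, as in \cite{CG}. The terms of size $W$ are cancelled by the classical weight of Rayleigh and Arnold, used for instance in \cite{MW}.
\item {\bf Step 3.} We show by compactness that the unstable eigenvalue persists for the exact flows. This proves Theorem \ref{TeoDynamo}.
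\item {\bf Step 4.} We construct solutions of finite energy on an unstable manifold, following the method of \cite{JS2} (see also \cite{ABC,HWY}). This proves Theorem \ref{TeoMain}.
\end{itemize}

\section{A dynamo in the slender limit - Step 1}\label{Sec1}
The axial velocity of the limit flow is
\begin{equation}\label{Defw}
w(s)=\frac1\pi\int_0^\infty\frac{e^{-s/(1+\sigma)}}{(1+\sigma)\sqrt\sigma}\,d\sigma .
\end{equation}
In $\mathbb R^{2n}$ the heat flow at time $1$ maps $e^{-s/\sigma}$ to $(\frac{\sigma}{1+\sigma})^ne^{-s/(1+\sigma)}$. Hence $w$ is the planar heat flow at time $1$ of $(\pi s)^{-1/2}$. It is smooth and strictly decreasing, with $w(0)=1$, $w'(0)=-\frac12$ and $0<w\leq C(1+s)^{-1/2}$.

We now define the swirl. For $\alpha_1,\alpha_2\in\mathbb R$ and $R,W\geq1$, let $z=y_3/W$ and
\begin{equation}\label{Omegain}
\Omega^{in}=\frac{\alpha_1z}{\sqrt\pi\,(s+z^2/R^2)^{3/2}}+\frac{\alpha_2}{s+z^2/R^2}.
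\end{equation}
We regard functions of $r$ as radial functions of $\xi\in\mathbb R^4$, and we put $w_t(\xi)=t^{-1/2}w(|\xi|^2/4t)$. Let $(\mathcal X_t,\mathcal Y_t)$ be the Brownian motion in $\mathbb R^4\times\mathbb R$ generated by the Laplacian. The function
\begin{equation}\label{FK}
\bar\Omega_t(\xi,z)=\mathbb E\,\Omega^{in}\big(\xi+\mathcal X_t,\ z+W^{-1}\mathcal Y_t-I_t\big),\qquad I_t=\int_0^tw_{t-t'}(\xi+\mathcal X_{t'})\,dt'\in[0,2\sqrt t],
\end{equation}
solves $\partial_t\bar\Omega_t+w_t\partial_z\bar\Omega_t=\Delta_5\bar\Omega_t$ with datum $\Omega^{in}$, where $\Delta_5=\Delta_\xi+W^{-2}\partial_z^2$. By scaling, $\bar\Omega_t=t^{-1}\bar\Omega(\cdot/\sqrt t)$ with $\bar\Omega=\bar\Omega_1$. Therefore
\begin{equation}\label{EqOmegabar}
-(\mathcal D+1)\bar\Omega+Ww\,\partial_3\bar\Omega=0 .
\end{equation}

\begin{Lemme}\label{LemSwirl}
Let $\rho_W=(1+s+z^2)^{1/2}$. With constants $C$ depending only on $\alpha_1,\alpha_2$, and $C_R$ depending also on $R$, we have:
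\begin{itemize}
\item[1)] $|\bar\Omega|\leq C(1+|z|)(1+s)^{-1}$ and $|\partial_z\bar\Omega|\leq C(1+s)^{-3/2}$, and $\partial_z\bar\Omega$ is $\frac12$-H\"older in $z$ with constant $C$;
\item[2)] $|\bar\Omega|\leq C_R\rho_W^{-2}$ and $|\partial_z\bar\Omega|+|\vn_h\bar\Omega|+|\bar\Omega-e^{\Delta_5}\Omega^{in}|\leq C_R\rho_W^{-3}$;
\item[3)] as $R,W\to\infty$, $\bar\Omega$ converges pointwise to
$$\Omega_\infty=\alpha_1\big(z\Omega_1(s)+\Omega_0(s)\big)+\alpha_2\Omega_2(s),$$
where $\Omega_1=-2w'$, $\Omega_2=(1-e^{-s})/s$, and $\Omega_0$ is a fixed real function, smooth and bounded on $[0,\infty[$.
\end{itemize}
\end{Lemme}
{\bf Proof.} For $0<j<4$ we have $\mathbb E|\xi+\mathcal X_1|^{-j}\leq C_j(1+s)^{-j/2}$. Formula (\ref{FK}) commutes with $\partial_z$, because $I_t$ does not depend on $z$. Uniformly in $R$, we have $|\Omega^{in}|\leq C(|z|r^{-3}+r^{-2})$ and $|\partial_z^j\Omega^{in}|\leq Cr^{-2-j}$ for $j=1,2$. In particular $\partial_z\Omega^{in}$ is $\frac12$-H\"older in $z$ with constant $Cr^{-7/2}$. This gives \emph{1)}.

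For $j=2,3$ we also have
\begin{equation}\label{Average}
\mathbb E\big(|\xi+\mathcal X_1|^2+|z+W^{-1}\mathcal Y_1-I_1|^2\big)^{-j/2}\leq C\rho_W^{-j}.
\end{equation}
Indeed the integrand is at most $C\rho_W^{-j}$ outside an event of probability $Ce^{-c\rho_W^2}$. On that event we bound it by $|\xi+\mathcal X_1|^{-j}$ and use H\"older's inequality with exponent $\frac76$. This proves the bounds on $\bar\Omega$ and $\partial_z\bar\Omega$ in \emph{2)}. By scaling, $|w_t\partial_z\bar\Omega_t|\leq C_Rt^{-1/2}(t+s+z^2)^{-3/2}$. The two other bounds follow from
$$\bar\Omega=e^{\Delta_5}\Omega^{in}-\int_0^1e^{(1-t)\Delta_5}(w_t\partial_z\bar\Omega_t)\,dt,$$
from $|\vn_h\Omega^{in}|\leq C_R(s+z^2)^{-3/2}$ and $|\vn_he^{t\Delta_5}f|\leq Ct^{-1/2}e^{2t\Delta_5}|f|$, and from the argument used for (\ref{Average}).

Point \emph{3)} follows by dominated convergence. The functions $\Omega_1$ and $\Omega_2$ are the heat flows in $\mathbb R^4$ of $\pi^{-1/2}s^{-3/2}$ and $s^{-1}$, and $|\Omega_0|\leq2\Omega_1$. Passing to the limit in (\ref{EqOmegabar}) gives the elliptic equation $(\Delta_\xi+\frac12\xi\cdot\nabla_\xi+1)\Omega_0=w\Omega_1$ in $\mathbb R^4$. So $\Omega_0$ is smooth and radial, hence smooth in $s$.\hfill$\blacksquare$\\

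In the coordinates $(y_h,z)$, the limit flow and its induction operator are
\begin{equation}\label{Linfty}
\begin{gathered}
\vV=\Omega_\infty y^\perp+w\,\vec e_3,\\
\mathcal L_\infty\vb=\eta\Delta_h\vb+\tfrac12(1+y_h\cdot\vn_h+z\partial_z)\vb-(\vV\cdot\vn)\vb+(\vb\cdot\vn)\vV .
\end{gathered}
\end{equation}
Let $\mathcal S=\eta\Delta_h+\frac12y_h\cdot\vn_h+(\frac z2-w)\partial_z-\Omega_\infty\partial_\theta$. Suppose that $\div\vb=0$ and put $p=y_h\cdot\vb_h$. Since $y_h\cdot\vV_h=0$ and $y_h\cdot\Delta_h\vb_h=\Delta_hp+2\partial_zb_3$, we find
\begin{equation}\label{Closed}
y_h\cdot(\mathcal L_\infty\vb)_h=\mathcal Sp+2\eta\,\partial_zb_3,\qquad(\mathcal L_\infty\vb)_3=\mathcal Sb_3+\tfrac12b_3+\tfrac12w'p .
\end{equation}
This is a closed system for $(p,b_3)$. For pairs $f=(f_1,f_2)$ with $\partial_\theta f=if$, the transposed eigenvalue problem is
\begin{equation}\label{Adj}
\lambda_0f=\eta\Delta_hf-\tfrac12y_h\cdot\vn_hf+(w-\tfrac z2)\partial_zf+i\Omega_\infty f+\begin{pmatrix}-\frac32&\frac12w'\\-2\eta\partial_z&-1\end{pmatrix}f .
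\end{equation}

\begin{Proposition}\label{PropLimit}
For every $N$ there are real $\alpha_1,\alpha_2$ and a number $\lambda_0$ with $\Re\lambda_0>N$ such that (\ref{Adj}) has a solution $f\neq0$ with $\partial_\theta f=if$. This solution is a smooth function of $z\in\mathbb R$ with values in $H^1(e^{-r^2/4\eta}dy_h)$, and the norms of $f$ and $\partial_zf$ in this space are at most $Ce^{Cz^2}$.
\end{Proposition}
{\bf Proof.} We divide the proof into four parts.\\

\noindent\emph{a) Change of unknown.} Let $v=1-\Omega_2$. Then $0\leq v\leq1$, $v'(0)=\frac12$, and $v$ is comparable to $\min(s,1)$. Put
$$\Phi=2w+2(\Omega_1-1)+\Omega_0,\qquad\Phi_1=\Phi-\Phi(0)-2\Phi'(0)v .$$
These functions are real, and
\begin{equation}\label{Vanish}
|1-w|+|1-\Omega_1|\leq Cv,\qquad|\Phi_1|\leq Cv^2,\qquad|\vn_hv|^2\leq Cv .
\end{equation}
For $\ep>0$ and $c\in\mathbb C$ we set
$$\alpha_1=\frac1{\ep^2},\qquad\alpha_2=\frac{2\Phi'(0)-ic}{\ep^2},\qquad z=2+\ep\zeta,\qquad f=e^{2iz/\ep^2}\Big(\frac{\ep}{4\sqrt\eta}F_1,\ F_2\Big).$$
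Then (\ref{Adj}) becomes $\mathcal T_cF=(\lambda_0-i\alpha_2-i\ep^{-2}\Phi(0))F$, where
\begin{equation}\label{DefT}
-\mathcal T_c=-\eta\Delta_h+\tfrac12y_h\cdot\vn_h+\frac{c\,v}{\ep^2}-\frac{\sqrt\eta}{\ep}J+\tfrac12\zeta\partial_\zeta+\mathcal R_1\partial_\zeta+\mathcal R_2\,\zeta+\mathcal R_3,
\end{equation}
$$J=\begin{pmatrix}0&-1\\-i&0\end{pmatrix},\qquad\mathcal R_1=\frac{1-w}{\ep}+\begin{pmatrix}0&0\\\frac{\sqrt\eta}2&0\end{pmatrix},\qquad\mathcal R_2=i\,\frac{1-\Omega_1}{\ep},$$
$$\mathcal R_3=-\frac{i\Phi_1}{\ep^2}+\begin{pmatrix}\frac32&-\sqrt\eta\,\frac{1-\Omega_1}{\ep}\\0&1\end{pmatrix}.$$
The matrix $J$ is unitary, with eigenvalues $\pm e^{i\pi/4}$. The parameter $\alpha_2$ is real exactly when $c\in i\mathbb R$. We therefore need an eigenvalue of $\mathcal T_c$ with real part larger than $N$, for some $\ep>0$ and some $c\in i\mathbb R$.\\

\noindent\emph{b) The function space.} Let $\vartheta\in\,]0,1[$, to be chosen below. For $\zeta=X+iY\in\mathbb C$ put
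$$Q=\vartheta X^2+Y^2/\vartheta,\qquad\varpi=\partial_\zeta Q=\vartheta X-iY/\vartheta,\qquad\text{so that}\quad\Re(\zeta\varpi)=Q .$$
Let $\mathcal F$ be the space of entire functions in $L^2(\mathbb C,e^{-Q}dXdY)$. Multiplication by $e^{(1/\vartheta-\vartheta)\zeta^2/4}$ maps $\mathcal F$ isometrically onto a standard Fock space. In particular the reproducing kernels of $\mathcal F$ stay in $\mathcal F$ after multiplication by any polynomial. An integration by parts shows that, in the scalar product of $\mathcal F$, the operators $\partial_\zeta$ and $\zeta\partial_\zeta$ act as multiplication by $\varpi$ and by $\zeta\varpi-1$.

Let $\mathcal E$ be the subspace of $L^2(e^{-r^2/4\eta}dy_h;\mathbb C^2)$ on which $\partial_\theta=i$. We define $-\mathcal T_c$ on $\mathcal E\otimes\mathcal F$ by the form
$$\mathfrak a_c(F,G)=\eta\langle\vn_hF,\vn_hG\rangle+\Big\langle\Big(\frac{cv}{\ep^2}-\frac{\sqrt\eta}{\ep}J+\mathcal Z\Big)F,G\Big\rangle,\qquad\mathcal Z=\frac{\zeta\varpi-1}2+\mathcal R_1\varpi+\mathcal R_2\zeta+\mathcal R_3,$$
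whose domain consists of the $F$ for which $\vn_hF$ and $|\zeta|F$ are square integrable. Put $v_\ep=v/\ep$. The term containing $\Phi_1$ is purely imaginary, and $\vartheta|X|+|Y|\leq\sqrt{2\vartheta Q}$. Hence (\ref{Vanish}) gives, for the Hermitian part of $\mathcal Z$,
\begin{equation}\label{ReZ}
\Re\mathcal Z\geq\tfrac12Q-Cv_\ep(\vartheta|X|+|Y|)-C(1+v_\ep+|\varpi|)\geq\tfrac14Q-C_0\vartheta v_\ep^2-C_\vartheta .
\end{equation}
Here $C_0$ is independent of $\vartheta$ and $\ep$, and $C_\vartheta$ is independent of $\ep$. For fixed $\ep$ we also have $|\mathcal Z|\leq C(1+Q)$, so $\mathfrak a_c$ is closed and sectorial. Its domain is compactly embedded in $\mathcal E\otimes\mathcal F$: the Ornstein--Uhlenbeck operator has compact resolvent in $\mathcal E$, and the set $\{\|(1+|\zeta|)\varphi\|\leq1\}$ is compact in $\mathcal F$ by Montel's theorem. Thus $\mathcal T_c$ generates an analytic semigroup of compact operators.\\

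\noindent\emph{c) An eigenvalue for $c=\frac18$.} The scalar operator $H_\ep=-\eta\Delta_h+\frac12y_h\cdot\vn_h+\frac{v}{8\ep^2}$ is self-adjoint in $\mathcal E$. Its potential has a single well, at $r=0$, where it is equivalent to $r^2/(64\ep^2)$. By the harmonic approximation \cite{Si}, its two lowest eigenvalues in the sector $\partial_\theta=i$ satisfy
$$\ep E_\ep\to\tfrac12\sqrt\eta,\qquad\ep E_\ep'\to\sqrt\eta\qquad(\ep\to0).$$
Let $e_\ep\in\mathcal E$ be a unit vector with $H_\ep e_\ep=E_\ep e_\ep$ and $Je_\ep=e^{i\pi/4}e_\ep$. Let $m_j=\langle v_\ep^je_\ep,e_\ep\rangle$. Testing the eigenvalue equation with $\ep v_\ep^je_\ep$ and using $\ep|\vn_hv_\ep|^2\leq Cv_\ep$, we get $\frac18m_1\leq\ep E_\ep$ and $\frac18m_{j+1}\leq\ep E_\ep m_j+Cj^2m_{j-1}$. Hence
\begin{equation}\label{Moments}
\|(1+v_\ep)^2e_\ep\|\leq C .
\end{equation}
We set
$$\sigma_\ep=\frac{\sqrt\eta}{\ep}e^{i\pi/4}-E_\ep,\qquad\text{so that}\quad\ep\Re\sigma_\ep\to\sqrt\eta\,\Big(\frac1{\sqrt2}-\frac12\Big)>0 .$$
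Write $F=e_\ep\otimes\varphi+F^\perp$, with $F^\perp(\cdot,\zeta)$ orthogonal to $e_\ep$. The operator $H_\ep-\frac{\sqrt\eta}\ep J+\sigma_\ep$ is normal and vanishes on $e_\ep$. On the orthogonal complement its real part is at least $1/(C\ep)$. It is also at least $\frac18v_\ep^2-C/\ep$, because $v^2\leq v$. Taking a convex combination, we see that the real part of its form is at least $c_1(\ep^{-1}\|F^\perp\|^2+\|v_\ep F^\perp\|^2)$, with $c_1>0$ independent of $\ep$ and $\vartheta$.

By (\ref{Moments}), $\|v_\ep F\|^2\leq2\|v_\ep F^\perp\|^2+C\|F\|^2$. We now fix $\vartheta$ with $2C_0\vartheta\leq c_1$. By (\ref{ReZ}) there is $\Lambda$, independent of small $\ep$, such that
\begin{equation}\label{Garding}
\Re\mathfrak a_{1/8}(F,F)+(\Lambda+\Re\sigma_\ep)\|F\|^2\geq\frac{c_1}{\ep}\|F^\perp\|^2+\frac14\|(1+Q)^{1/2}F\|^2 .
\end{equation}
Let $K_\ep=(\Lambda+\sigma_\ep-\mathcal T_{1/8})^{-1}$. If $\|G\|\leq1$ and $F=K_\ep G$, then (\ref{Garding}) shows that $\|F^\perp\|\leq C\sqrt\ep$ and that $\varphi$ lies in a fixed compact subset of $\mathcal F$. We conjugate $K_\ep$ by a unitary map of $\mathcal E$ which sends $e_\ep$ to a fixed vector. Since each $K_\ep$ is compact, the compactness hypothesis of Lemma \ref{LemCC} then holds along any sequence $\ep\to0$.

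We have $|\mathcal R_j|\leq C(1+v_\ep)^2$, so the numbers $\langle\mathcal R_je_\ep,e_\ep\rangle$ are bounded by (\ref{Moments}). We choose a sequence $\ep\to0$ along which they have limits $r_j$. Put $\zeta_*=-2r_1$ and $\ell(F)=\varphi(\zeta_*)$. We test the equation for $F=K_\ep G$ with the product of $e_\ep$ and the reproducing kernel at $\zeta_*$. The contribution of $F^\perp$ is $O(\sqrt\ep)$ by (\ref{Moments}), and we obtain
$$(\Lambda+r_2\zeta_*+r_3)\varphi(\zeta_*)+(\tfrac12\zeta_*+r_1)\varphi'(\zeta_*)=\ell(G)+o(1).$$
The second term vanishes by the choice of $\zeta_*$. Lemma \ref{LemCC} now shows that, along a subsequence, $\mathcal T_{1/8}$ has an eigenvalue $\sigma_\ep+O(1)$. We fix $\ep$ such that its real part exceeds $N$.\\

\noindent\emph{d) Return to real flows.} The parameter $c$ enters (\ref{DefT}) only through the bounded non-negative function $v$. Hence $c\mapsto e^{n\mathcal T_c}$ is entire, and $\|e^{n\mathcal T_c}\|\leq e^{Cn}$ for all $\Re c\geq0$. The functions $c\mapsto\frac1n\log\|e^{n\mathcal T_c}\|$ are thus subharmonic and uniformly bounded above in this half-plane. Their values at $c=\frac18$ are at most the Poisson integrals of their boundary values.

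As $n\to\infty$, these functions converge to the logarithm of the spectral radius of $e^{\mathcal T_c}$, which exceeds $N$ at $c=\frac18$. By Fatou's lemma it exceeds $N$ at some $c\in i\mathbb R$. Since the semigroup is compact, $\mathcal T_c$ then has an eigenvalue with real part larger than $N$.

The corresponding eigenfunction is an entire function of $\zeta$ with values in $H^1(e^{-r^2/4\eta}dy_h)$. Testing with reproducing kernels shows that it solves the differential equation at every $\zeta$. We restrict it to real $\zeta$. Cauchy's estimates on unit discs give the growth bound.\hfill$\blacksquare$

\section{Exact self-similar flows - Step 2}\label{Sec2}
We fix $\alpha_1,\alpha_2\in\mathbb R$, and constants may now depend on them. Let $\vV$ be as in (\ref{Linfty}).

\begin{Proposition}\label{PropFlows}
There are axisymmetric self-similar flows $\vu_n$ and numbers $W_n\to\infty$ such that the fields
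$$\vV_n(y_h,z)=\big(\vu_{n,h},\ W_n^{-1}u_{n,3}\big)(y_h,W_nz)$$
can be written $\vV_n=\vV_n^\flat+\vV_n^\sharp$, where:
\begin{itemize}
\item[1)] $|\vV^\flat_{n,h}|\leq C(1+|z|)$ and $|V^\flat_{n,3}|+|\partial_z\vV^\flat_n|\leq C$;
\item[2)] $\vV_n^\flat\to\vV$ pointwise, and $V^\flat_{n,3}\to w$ locally uniformly;
\item[3)] $\vV_n^\sharp\to0$ in $H^1(\R,dy_h\,dz)$.
\end{itemize}
\end{Proposition}

The initial datum of the jet $w$ is singular on the whole axis, so we first replace it by a jet of finite length $L$. We always assume $W\geq2$ and $L\geq W^6$. Put $Z=y_3/L$ and $\rho_L=(1+s+Z^2)^{1/2}\leq\rho_W$, and define
$$\psi^{in}=\frac1{\sqrt{\pi(s+Z^2)}},\qquad\psi=e^{\Delta_5}\psi^{in},\qquad w_L=2\partial_s(s\psi),\qquad g=\partial_s^2w_L,$$
$$\vj=W\,\vn\wedge(\psi y^\perp)=W(-y_h\partial_3\psi,\ w_L),\qquad\bar q=-W\Delta_5\psi=-\tfrac W2\partial_sw_L-W\partial_3^2\psi .$$
The field $\vj$ is the heat flow at time $1$ of a field homogeneous of degree $-1$, and $\vn\wedge\vj=\bar qy^\perp$. It follows that $(\Delta+\frac12y\cdot\vn+\frac12)\vj=0$. Taking the curl of this identity, and differentiating its third component twice in $s$, we get
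\begin{equation}\label{Eqg}
(\mathcal D+\tfrac32)\bar q=0,\qquad\mathcal Dg=-\tfrac52g-\partial_sg .
\end{equation}

\begin{Lemme}\label{LemJet}
Uniformly in $L$, for all $i\geq0$ and $j\geq1$, we have
\begin{equation}\label{Estpsi}
|\partial_s^i\psi|\leq C_i\rho_L^{-1-2i},\qquad|\partial_s^i\partial_3^j\psi|\leq C_{ij}L^{-1}\rho_L^{-1-2i-j}.
\end{equation}
There is an absolute constant $\theta_0<1$ such that
\begin{equation}\label{Estg}
C^{-1}\rho_L^{-5}\leq g\leq C\rho_L^{-5},\qquad0\leq-\partial_sg\leq\theta_0g,\qquad|\vn_hg|+L|\partial_3g|\leq Cg .
\end{equation}
Moreover $w_L\to w$ as $L\to\infty$ and $Z\to0$, uniformly in $s$.
\end{Lemme}
{\bf Proof.} We have $\psi^{in}=\frac1\pi\int_0^\infty e^{-(s+Z^2)/\sigma}\sigma^{-3/2}d\sigma$. With $\sigma_L=\sigma+4/L^2$, this gives
$$\psi=\frac1\pi\int_0^\infty\frac{\sigma}{(1+\sigma)^2\sqrt{\sigma_L}}\exp\Big(-\frac s{1+\sigma}-\frac{Z^2}{\sigma_L}\Big)d\sigma .$$
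Note that $\sigma\leq\sigma_L\leq1+\sigma$. Each derivative $\partial_s$ costs a factor $(1+\sigma)^{-1}$. Each derivative $\partial_3$ costs $C(L^2\sigma_L)^{-1/2}$, which is bounded both by $CL^{-1}\sigma^{-1/2}$ and by $C(1+\sigma)^{-1/2}$. Using the first bound once and the second bound $j-1$ times, we get (\ref{Estpsi}).

Next, $2\partial_s(s\psi^{in})=\frac1\pi\int_0^\infty e^{-(s+Z^2)/\sigma}(1+2Z^2/\sigma)\sigma^{-3/2}d\sigma$, and $w_L$ is the heat flow in $\R$ of this function. Thus
$$w_L=\frac1\pi\int_0^\infty\frac{e^{-s/(1+\sigma)}}{(1+\sigma)\sqrt\sigma}\,\chi\,d\sigma,\qquad\chi=e^{\partial_3^2}\Big[\Big(1+\frac{2Z^2}\sigma\Big)e^{-Z^2/\sigma}\Big]\geq\sqrt{\frac\sigma{\sigma_L}}\,e^{-Z^2/\sigma_L}.$$
Since $\chi$ is bounded and tends to $1$ as $L\to\infty$ and $Z\to0$, we obtain $w_L\to w$. Since $\chi>0$, we obtain $\partial_sg\leq0$. Keeping only the range $\sigma\geq\rho_L^2$, we find
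$$g+\partial_sg=\frac1\pi\int_0^\infty\frac{\sqrt\sigma\,e^{-s/(1+\sigma)}}{(1+\sigma)^4}\,\chi\,d\sigma\geq C^{-1}\rho_L^{-5}.$$
Together with (\ref{Estpsi}) this proves (\ref{Estg}).\hfill$\blacksquare$\\

We record the following consequences of (\ref{Estpsi}):
\begin{equation}\label{Estj}
\begin{gathered}
|j_3|\leq\frac{CW}{\rho_L},\qquad|\vj_h|\leq\frac{CW}{L}\frac r{\rho_L^2},\qquad|\partial_3\vj\,|+\Big|\partial_3\frac{j_r}r\Big|\leq\frac{CW}L,\\
\Big|\vn\bar q+\frac W4g\,(y_h,0)\Big|+|\partial_3\vn\bar q|\leq\frac{CW}{L\rho_L^4}.
\end{gathered}
\end{equation}

Let $G_1=g$ and $G_2=g^{4/5}$. For a pair $\mathbf f=(q,\omega)$ of real axisymmetric functions we write $\tilde q=G_1^{-1/2}q$ and $\tilde\omega=G_2^{-1/2}\omega$. Thus $|\tilde q|\simeq\rho_L^{5/2}|q|$ and $|\tilde\omega|\simeq\rho_L^2|\omega|$. Let $X$ and $X'$ be the spaces of pairs for which $(\tilde q,\tilde\omega)$ belongs to $H^1(\R)$ and to $H^{-1}(\R)$ respectively. The field
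$$\vv=\mathbb P\Big(\vec e_3\int_r^\infty q(r',y_3)\,r'dr'\Big)$$
is axisymmetric without swirl, and $\vn\wedge\vv=qy^\perp$. By Hardy's inequality,
\begin{equation}\label{BS}
\|\vv\|_{L^2}\leq\|r^2q\|_{L^2},\qquad\|v_r/r\|_{L^2}\leq\|\vn\otimes\vv\|_{L^2}=\|rq\|_{L^2},\qquad\text{so}\quad\|\vv\|_{H^1}\leq C\|\tilde q\|_{L^2}.
\end{equation}
We look for a self-similar flow of the form
\begin{equation}\label{Ansatz}
\vu=\vj+\bar\Omega y^\perp+\vv+\omega y^\perp .
\end{equation}
By (\ref{EqOmegabar}) and (\ref{Eqg}), the equations (\ref{Profile}) become $\mathcal A\mathbf f=\mathbf E+\mathcal N(\mathbf f)$, where
\begin{align*}
(\mathcal A\mathbf f)_1&=-(\mathcal D+\tfrac32)q+\vj\cdot\vn q+\vv\cdot\vn\bar q-2\partial_3(\bar\Omega\omega),\\
(\mathcal A\mathbf f)_2&=-(\mathcal D+1)\omega+\vj\cdot\vn\omega+\frac{2j_r}r\omega+\div(\bar\Omega\vv)+\frac{2v_r}r\bar\Omega,\\
\mathbf E&=\Big(\partial_3(\bar\Omega^2)-\vj\cdot\vn\bar q,\ \ (Ww\,\vec e_3-\vj\,)\cdot\vn\bar\Omega-\frac{2j_r}r\bar\Omega\Big),\\
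\mathcal N(\mathbf f)&=\Big(\partial_3(\omega^2)-\vv\cdot\vn q,\ \ -\vv\cdot\vn\omega-\frac{2v_r}r\omega\Big).
\end{align*}

The swirl $\bar\Omega$ is large, and the coupling between $q$ and $\omega$ is not small at axial frequencies of order one. However, the term $\frac12y_3\partial_3$ carries every frequency through this range in a bounded time. We exploit this with a Fourier multiplier in $y_3$. For an even real function $\gamma\in\mathcal C_0^\infty(\mathbb R\setminus\{0\})$ let
$$m=m(D_3),\qquad m(k)=\exp\Big(-2\int_0^{|k|}\gamma(k')\frac{dk'}{k'}\Big).$$
Each of $m$, $m^{-1}$ and $\gamma(D_3)$ is the sum of a multiple of the identity and a convolution in $y_3$ with a Schwartz function. These operators are therefore bounded on $X$ and $X'$, uniformly in $L$.

\begin{Lemme}\label{LemInverse}
There are an absolute constant $c_0>0$ and, for each $R$, constants $K$ and $C_R$ with the following property. Assume that $\gamma\geq-c_0$ everywhere and $\gamma\geq K^4$ for $K^{-1}\leq|k|\leq K$. If $W\geq W_0(R,\gamma)$, then $m\mathcal Am^{-1}$ has a linear right inverse from $X'$ to $X$ of norm at most $C_R$. The equations are understood in the sense of distributions on $\{r>0\}$.
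\end{Lemme}
{\bf Proof.} We write $o(1)$ for quantities which tend to $0$ as $W\to\infty$, for fixed $R$ and $\gamma$ and uniformly in $L\geq W^6$.

If $|\partial_3a|\leq\delta\rho_L^{-j}$, the mean value theorem gives $\|\rho_L^{i+j}[m,a]f\|_{L^2}\leq C_\gamma\delta\|\rho_L^if\|_{L^2}$. The operator $m$ commutes with derivatives, with functions of $y_h$ and with the map $q\mapsto\vv$. Moreover $m(-\frac12y_3\partial_3)m^{-1}=-\frac12y_3\partial_3+\gamma(D_3)$. Using (\ref{Estj}), (\ref{BS}) and $|\partial_3\bar\Omega|\leq C_RW^{-1}\rho_L^{-3}$, we deduce that
\begin{equation}\label{Conj}
\|m\mathcal Am^{-1}-\mathcal A-\gamma(D_3)\|_{X\to X'}=o(1).
\end{equation}
Now let $\mathbf f=(q,\omega)$ be smooth with compact support in $\{r>0\}$. We test the first component of $(\mathcal A+\gamma(D_3))\mathbf f$ with $q/G_1$ and the second with $\omega/G_2$.
\begin{itemize}
\item \emph{Diffusion.} Recall that $dy=4\pi\,ds\,dy_3$. For $G>0$ and $f=G\phi$, integration by parts in $s$ and $y_3$ gives
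$$-\int\frac fG\,\mathcal Df\,dy=\int G|\vn\phi|^2dy+\int\Big(\frac34-\frac{\mathcal DG}{2G}\Big)\frac{f^2}G\,dy .$$
By (\ref{Eqg}) and (\ref{Estg}), $\mathcal DG_1\leq(-\frac52+\theta_0)G_1$. By concavity, $\mathcal DG_2\leq\frac45g^{-1/5}\mathcal Dg\leq-\frac65G_2$. After subtraction of $\frac32$ and $1$, the zero order coefficients are at least $\frac12(1-\theta_0)$ and $\frac7{20}$ respectively. Since $|\vn G_i|\leq CG_i$, these terms contribute at least $4c_0\|\tilde q\|_{H^1}^2$ and $4c_0\|\tilde\omega\|_{H^1}^2$, for an absolute $c_0>0$.

\item \emph{The jet.} We have $\div\vj=0$, and $|\vj\cdot\vn\log g|+|j_r/r|\leq CW/L$. So the terms containing $\vj$ contribute $o(1)\|\mathbf f\|_X^2$. By (\ref{Estj}), the term $\vv\cdot\vn\bar q$ contributes $o(1)\|\mathbf f\|^2_X$ plus
$$-\frac W4\int q\,y_h\cdot\vv_h\,dy=-\frac W4\,\vec e_3\cdot\int\vv\wedge(\vn\wedge\vv)\,dy=0 .$$
This cancellation is the reason for the choice $G_1=g$.

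\item \emph{The multiplier.} Let $\Pi$ be the projection on the axial frequencies $K^{-1}\leq|k|\leq K$. By (\ref{Estg}), $G_i^{-1/2}\gamma(D_3)G_i^{1/2}=\gamma(D_3)+o(1)$ on $L^2$. Up to $o(1)\|\mathbf f\|_X^2$, the two contributions are at least $K^4\|\Pi\tilde q\|_{L^2}^2-c_0\|\tilde q\|_{L^2}^2$ and $-c_0\|\tilde\omega\|_{L^2}^2$.

\item \emph{The coupling.} By Lemma \ref{LemSwirl} and (\ref{BS}), the last two terms of $(\mathcal A\mathbf f)_2$ contribute at most $C_R\|\tilde q\|_{L^2}\|\tilde\omega\|_{L^2}$ in absolute value. The last term of $(\mathcal A\mathbf f)_1$ contributes $2\int\Theta\tilde\omega\,\partial_3\tilde q\,dy+o(1)\|\mathbf f\|_X^2$, where $\Theta=\bar\Omega(G_2/G_1)^{1/2}$ satisfies $|\Theta|+|\partial_3\Theta|\leq C_R$. Outside the range of frequencies of $\Pi$ we have $|k|\leq(1+k^2)/K$. Plancherel's theorem then gives
$$\Big|\int\Theta\tilde\omega\,\partial_3\tilde q\,dy\Big|\leq C_R\|\tilde\omega\|_{H^1}\big(K^{-1}\|\tilde q\|_{H^1}+K\|\Pi\tilde q\|_{L^2}\big).$$
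\end{itemize}
We add the first tested equation to $\mu$ times the second. Up to $o(1)\|\mathbf f\|_X^2$, the sum is at least
\begin{multline*}
3c_0\big(\|\tilde q\|_{H^1}^2+\mu\|\tilde\omega\|_{H^1}^2\big)+K^4\|\Pi\tilde q\|_{L^2}^2-C_R\mu\|\tilde q\|_{L^2}\|\tilde\omega\|_{L^2}\\-C_R\|\tilde\omega\|_{H^1}\big(K^{-1}\|\tilde q\|_{H^1}+K\|\Pi\tilde q\|_{L^2}\big).
\end{multline*}
We choose first $\mu>0$ small and then $K$ large, both depending only on $R$. By Young's inequality this expression is then at least $c_0(\|\tilde q\|_{H^1}^2+\mu\|\tilde\omega\|_{H^1}^2)$. In view of (\ref{Conj}), Lemma \ref{LemLions} applies for large $W$.\hfill$\blacksquare$\\

\noindent{\bf Proof of Proposition \ref{PropFlows}.} Fix $R$, and let $0<\delta<1/(2K)$. We take $\gamma=\gamma_+-\gamma_-$. Here $\gamma_+\geq0$ is supported in $|k|\geq1/(2K)$ and satisfies $\gamma_+\geq K^4$ for $K^{-1}\leq|k|\leq K$, while $0\leq\gamma_-\leq c_0$ is supported in $0<|k|<\delta$. Since $\int_0^\delta dk/k=\infty$, we can choose $\gamma_-$ so that $m(k)\geq1/\delta$ for $|k|\geq\delta$. Then
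\begin{equation}\label{Propm}
m(0)=1,\qquad m\geq1,\qquad|k|\leq\delta\,m(k)(1+|k|).
\end{equation}

\noindent\emph{The error term.} We claim that
\begin{equation}\label{EstE}
\|m\mathbf E\|_{X'}\leq C_RW^{-1/2},
\end{equation}
with $C_R$ independent of $\delta$, if $W$ is large and then $L$ is large.

The main term is $\partial_3(\bar\Omega^2)=W^{-1}\phi$, where $\phi=\partial_z(\bar\Omega^2)$. By Lemma \ref{LemSwirl}, $|\phi|\leq C_R\rho_W^{-5}$. Since $dy=Wdy_h\,dz$, we get $\|\rho_L^{5/2}W^{-1}\phi\|_{L^2}\leq C_RW^{-1/2}$. The operator $m-1$ is a convolution with a rapidly decaying measure of mass zero, and $\phi$ is $\frac12$-H\"older in $z=y_3/W$. Hence $|(m-1)\phi|\leq C_{R,\gamma}\min(W^{-1/2},\rho_W^{-5})$, and this part contributes $o(W^{-1/2})$.

By (\ref{Estj}), $|\vj\cdot\vn\bar q|\leq CW^2L^{-1}\rho_L^{-5}$. The weighted $L^2$ norm of this term is at most $CW^2L^{-1/2}\leq C/W$. Finally, the second component of $\mathbf E$ satisfies
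$$\rho_L^2|\mathbf E_2|\leq C_R|w_L-w|\,\rho_W^{-1}+C_RWL^{-1}\rho_W^{-2}.$$
We have $|w_L-w|\leq C(1+r)^{-1}$ and $(1+r)^{-1}\rho_W^{-1}\in L^2(\R)$. So the right-hand side tends to $0$ in $L^2$ as $L\to\infty$ with $W$ fixed. This proves (\ref{EstE}).\\

\noindent\emph{The fixed point.} By (\ref{BS}) and Sobolev's inequality, the terms of $\mathcal N$ which contain $\vv$, multiplied by their weights, are bounded in $L^{6/5}\subset H^{-1}$ by $C\|\mathbf f\|_X^2$. Also $G_1^{-1/2}\omega^2\leq C\tilde\omega^2\in L^2$. Hence $\mathcal N$ is given by a bilinear map from $X\times X$ to $X'$ which is bounded uniformly in $W$ and $L$. We apply the contraction principle to the unknown $m\mathbf f$, using the right inverse of Lemma \ref{LemInverse}. For $W$ large and then $L$ large, we obtain a solution of $\mathcal A\mathbf f=\mathbf E+\mathcal N(\mathbf f)$ on $\{r>0\}$ with $\|m\mathbf f\|_X\leq C_RW^{-1/2}$.

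Weights which depend only on $r$ commute with $m$. By (\ref{BS}) and (\ref{Propm}), the field $\vu^\sharp=\vv+\omega y^\perp$ therefore satisfies
\begin{equation}\label{Remainder}
\|\vu^\sharp\|_{H^1}\leq C_RW^{-1/2},\qquad\|\partial_3\vu^\sharp\|_{L^2}\leq\delta\,C_RW^{-1/2},
\end{equation}
with $C_R$ still independent of $\delta$.\\

\noindent\emph{The field (\ref{Ansatz}) is a self-similar flow.} Write $\vu=\vu^{\,p}+\vu^{\,a}$, with $\vu^{\,p}=\vj+\vv$, $\vu^{\,a}=\Omega y^\perp$ and $\Omega=\bar\Omega+\omega$. We have $\vu\in L^4$, $\vu^{\,p}\in H^2_{loc}$ and $\Omega\in H^1_{loc}$. Let $\mathcal L_0=\Delta+\frac12+\frac12y\cdot\vn$. The distributions
$$\vn\wedge\big(-\mathcal L_0\vu^{\,p}+(\vu^{\,p}\cdot\vn)\vu^{\,p}-\Omega^2(y_h,0)\big)\quad\text{and}\quad-\mathcal L_0\vu^{\,a}+(\vu^{\,p}\cdot\vn)\vu^{\,a}+(\vu^{\,a}\cdot\vn)\vu^{\,p}$$
belong to $H^{-1}_{loc}(\R)$ and vanish outside the axis by (\ref{Profile}). A line has zero capacity, so they vanish everywhere. Thus $\vU=t^{-1/2}\vu(x/\sqrt t)$ solves the vorticity equation for $t>0$. Put
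\begin{equation}\label{Defa}
\va=W\,\vn\wedge(\psi^{in}y^\perp)+\Omega^{in}y^\perp .
\end{equation}
This field is divergence free, homogeneous of degree $-1$ and smooth outside the origin. By Lemma \ref{LemSwirl} and (\ref{Remainder}), $\vu-e^\Delta\va\in L^2$. Hence $\|\vU(t)-e^{t\Delta}\va\|_{L^2}=Ct^{1/4}$. Since $\|\vU\otimes\vU\|_{L^2}=Ct^{-1/4}$, the difference between the two sides of the identity in Definition \ref{DefSS} belongs to $\mathcal C([0,\infty[,L^2)$ and vanishes at $t=0$. This difference is divergence free and its curl solves the heat equation, so it is zero.\\

\noindent\emph{Choice of the sequence.} We take $R=n$, then $\delta$ with $\delta C_R\leq1/n$, then $W_n\geq n(1+C_R)$ large enough, and finally $L$. Let $\vV_n^\flat$ and $\vV_n^\sharp$ be the rescalings of $\vj+\bar\Omega y^\perp$ and $\vu^\sharp$. Points \emph{1)} and \emph{2)} follow from Lemmas \ref{LemSwirl} and \ref{LemJet} and from (\ref{Estj}). By (\ref{Remainder}),
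$$\|\vV_n^\sharp\|_{H^1}\leq W_n^{-1/2}\|\vu^\sharp\|_{H^1}+W_n^{1/2}\|\partial_3\vu^\sharp\|_{L^2}\leq2/n,$$
which is point \emph{3)}.\hfill$\blacksquare$

\section{Persistence of the unstable eigenvalue - Step 3}\label{Sec3}
\noindent{\bf Proof of Theorem \ref{TeoDynamo}.} Let $\alpha_1,\alpha_2,\lambda_0,f$ be given by Proposition \ref{PropLimit}, and let $\vu_n,\vV_n$ be given by Proposition \ref{PropFlows}. We rescale $\vb$ in the same way as $\vu_n$. This preserves the divergence-free condition and transforms $\mathcal L_{\vu_n}$ into
$$\mathcal L_n\vb=\eta(\Delta_h+W_n^{-2}\partial_z^2)\vb+\tfrac12(1+y_h\cdot\vn_h+z\partial_z)\vb-(\vV_n\cdot\vn)\vb+(\vb\cdot\vn)\vV_n .$$
In this section $\vn=(\vn_h,\partial_z)$. Let $\phi=\frac{r^2}{6\eta}+\frac\beta2z^2$, with $\beta$ to be chosen large, and write $\tilde b=e^\phi\vb$. Let $\mathcal H$ be the space of complex divergence-free fields with $\tilde b\in L^2$, and put
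$$\|\vb\|_*^2=\|\vn_h\tilde b\|_{L^2}^2+W_n^{-2}\|\partial_z\tilde b\|_{L^2}^2+\|(1+r+|z|)\tilde b\|_{L^2}^2 .$$
We shall apply Lemma \ref{LemCC} to $K_n=(\Lambda-\mathcal L_n)^{-1}$ on $\mathcal H$.\\

\noindent\emph{a) A uniform estimate.} The real part of the form of $\Lambda-\mathcal L_n$ in $L^2(e^{2\phi})$ is
\begin{multline}\label{FormLn}
\eta\|\vn_h\tilde b\|_{L^2}^2+\frac\eta{W_n^2}\|\partial_z\tilde b\|_{L^2}^2+\int\Big(\Lambda+\frac14+\frac{r^2}{18\eta}+\Big(\frac\beta2-\frac{\eta\beta^2}{W_n^2}\Big)z^2\Big)|\tilde b|^2\\
-\int(\vV_n\cdot\vn\phi)|\tilde b|^2-\Re\int(\tilde b\cdot\vn)\vV_n\cdot\overline{\tilde b}.
\end{multline}
After an integration by parts in $y_h$, the second line is bounded in absolute value by
\begin{equation}\label{Lower}
C\int|\vV_n\cdot\vn\phi||\tilde b|^2+|\vV_n||\tilde b||\vn_h\tilde b|+|\partial_z\vV_n||\tilde b_3||\tilde b| .
\end{equation}
The part of (\ref{Lower}) due to $\vV_n^\flat$ is at most
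$$C\int(1+|z|)|\tilde b|\big(r|\tilde b|+|\vn_h\tilde b|\big)+(1+\beta|z|)|\tilde b|^2,$$
with $C$ independent of $\beta$. It is absorbed by half of the first line of (\ref{FormLn}) if we choose $\beta$ large, and then $\Lambda$ and $n$ large.

For $\vV_n^\sharp$ we use the divergence-free condition as in \cite{CDGG}. It gives $\partial_z\tilde b_3=-\div_h\tilde b_h+\tilde b\cdot\vn\phi$, so $\|\tilde b_3\|_{H^1}\leq C\|\vb\|_*$. By the embeddings $H^1(\R)\subset L^\infty_zL^4_h$ and $H^1(\mathbb R^2)\subset L^4(\mathbb R^2)$,
\begin{equation}\label{Aniso}
\|\tilde b_3\|_{L^\infty_zL^4_h}+\|\tilde b\|_{L^2_zL^4_h}\leq C\|\vb\|_*,\qquad\big\||\vV_n^\sharp|\,\tilde b\big\|_{L^2}\leq C\|\vV_n^\sharp\|_{H^1}\|\vb\|_* .
\end{equation}
The part of (\ref{Lower}) due to $\vV_n^\sharp$ is thus at most $C\|\vV_n^\sharp\|_{H^1}\|\vb\|_*^2=o(1)\|\vb\|_*^2$. Hence, for large $n$, (\ref{FormLn}) is at least $\|\vb\|_*^2/C$ on divergence-free fields.

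For fixed $n$, the field $\vV_n$ is bounded with all its derivatives. For $\Lambda_n$ large, the Lax--Milgram theorem inverts $\Lambda_n-\mathcal L_n$ on all fields of $L^2(e^{2\phi})$, and the inverse is compact. It preserves $\mathcal H$. Indeed, if the source is divergence free, then $d=\div\vb\in L^2(e^{2\phi})$ solves
$$(\Lambda_n-1)d=\eta(\Delta_h+W_n^{-2}\partial_z^2)d+\tfrac12(y_h\cdot\vn_h+z\partial_z)d-\vV_n\cdot\vn d,$$
and the $L^2$ energy estimate gives $d=0$. So $\mathcal L_n$ has compact resolvent on $\mathcal H$. By the previous estimate $\Lambda$ is not an eigenvalue. Thus $K_n$ exists, is compact, and satisfies
\begin{equation}\label{Unif}
\|K_n\vec g\|_*\leq C\|\vec g\|_{\mathcal H}.
\end{equation}

\noindent\emph{b) Compactness.} Let $\|\vec g_n\|_{\mathcal H}\leq1$ and $\vb_n=K_n\vec g_n$, with $n\to\infty$. We must find a subsequence of $\vb_n$ which converges in $\mathcal H$. By (\ref{Unif}), it is enough to work in $L^2(D\times I)$ for a disc $D$ and a bounded interval $I$. The components $b_{n,3}$ are bounded in $H^1$, so they are relatively compact.

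We write the equation in divergence form. Its flux in the direction $z$ is
$$\vec\Gamma_n=\Big(V_{n,3}-\frac z2\Big)\vb_n-b_{n,3}\vV_n-\frac{\eta}{W_n^2}\partial_z\vb_n .$$
By (\ref{Aniso}) and (\ref{Unif}), all the fluxes are bounded in $L^2(D\times I)$. Hence $\partial_z\vec\Gamma_n$ is bounded in $L^2(I,H^{-1}(D))$, and $\vec\Gamma_n$ is relatively compact in this space by the Aubin--Lions lemma. By Proposition \ref{PropFlows}, (\ref{Aniso}) and (\ref{Unif}),
$$\vec\Gamma_n-\Big(w-\frac z2\Big)\vb_n+b_{n,3}\vV\longrightarrow0\quad\text{in }L^2(D\times I).$$
So $(w-\frac z2)\vb_n$ is relatively compact in $L^2(I,H^{-1}(D))$. It is bounded in $L^2(I,H^1(D))$, hence relatively compact in $L^2(D\times I)$. Finally, by (\ref{Aniso}),
$$\int_{(D\times I)\cap\{|w-z/2|<\delta\}}|\vb_n|^2\leq C\sup_z\big|\{y_h\in D:\ |w-\tfrac z2|<\delta\}\big|^{1/2}.$$
The right-hand side tends to $0$ with $\delta$, because $w$ is strictly decreasing. This proves the compactness hypothesis of Lemma \ref{LemCC}.\\

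\noindent\emph{c) The linear form.} We define
$$\ell(\vb)=\int f_1\,y_h\cdot\vb_h+f_2\,b_3\ dy_h\,dz .$$
We take $\beta$ large compared with the constant in the growth bound of Proposition \ref{PropLimit}. Since $\frac1{3\eta}>\frac1{4\eta}$, the functions $f$, $\vn_hf$ and $\partial_zf$ belong to $L^2(e^{-2\phi})$, even after multiplication by a polynomial. In particular $\ell$ is continuous on $\mathcal H$.

The form $\ell$ is not zero. Otherwise $(f_1y_h,f_2)$ would be the gradient of a function, and this function would be independent of $\theta$ because $(f_1y_h,f_2)\cdot y^\perp=0$. Then $f$ would be independent of $\theta$, in contradiction with $\partial_\theta f=if\neq0$.

Let $\vec g\in\mathcal H$, and let $\vb$ be a limit point of $K_n\vec g$. Then $\vn_h\tilde b\in L^2$, and $(\Lambda-\mathcal L_\infty)\vb=\vec g$ in the sense of distributions. We use (\ref{Closed}) and test with $f$, which is allowed by the integrability just noted. By (\ref{Adj}) we obtain $(\Lambda-\lambda_0)\ell(\vb)=\ell(\vec g)$. Hence $(\Lambda-\lambda_0)\ell(K_n\vec g)\to\ell(\vec g)$.

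By Lemma \ref{LemCC}, along a subsequence, $\mathcal L_n$ has eigenvalues on $\mathcal H$ which converge to $\lambda_0$. The eigenfunctions have finite norm $\|\cdot\|_*$, so they belong to $H^1$. We take $\vu=\vu_n$ with $n$ large in this subsequence.\hfill$\blacksquare$

\section{Creation of the magnetic field - Step 4}\label{Sec4}
\noindent{\bf Proof of Theorem \ref{TeoMain}.} Let $\vu$ be given by Theorem \ref{TeoDynamo}, with $\Re\lambda>N+2$, and let $\va$ be its datum (\ref{Defa}). Multiplying $\psi^{in}$ and $\Omega^{in}$ by a radial cut-off function gives the truncation $\va_c$ of the Introduction. We treat at once a general $\vB_0\in L^2\cap L^4$.

With $\tau=\log t$ and $y=x/\sqrt t$, we look for a solution of the form
$$\vU=t^{-1/2}\big(\vu+\vec h_1+\vec\varphi_1\big)(\tau,y),\qquad\vB=t^{-1/2}\big(\vec h_2+\vec\varphi_2\big)(\tau,y).$$
Here $t^{-1/2}\vec h_1=e^{t\Delta}(\vU_0-\va)$ and $t^{-1/2}\vec h_2=e^{\eta t\Delta}\vB_0$, so that $\|\vec h_i(\tau)\|_{L^4}\leq Ce^{\tau/8}$. With $\eta_1=1$ and $\eta_2=\eta$, the equations become
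\begin{equation}\label{Eqphi}
\partial_\tau\vec\varphi_i=(\eta_i\Delta+\tfrac12+\tfrac12y\cdot\vn)\vec\varphi_i-\mathbb P\div(\mathcal B_i\vec\varphi_i+\mathcal Q_i),\qquad i=1,2,
\end{equation}
where $\mathcal B_1\vec\varphi=\vu\otimes\vec\varphi+\vec\varphi\otimes\vu$, $\mathcal B_2\vec\varphi=\vu\otimes\vec\varphi-\vec\varphi\otimes\vu$ and, writing $\vec k_i=\vec h_i+\vec\varphi_i$,
$$\mathcal Q_1=\mathcal B_1\vec h_1+\vec k_1\otimes\vec k_1-\vec k_2\otimes\vec k_2,\qquad\mathcal Q_2=\mathcal B_2\vec h_2+\vec k_1\otimes\vec k_2-\vec k_2\otimes\vec k_1 .$$

\noindent\emph{a) The linear semigroups.} Let $Y$ be the space of divergence-free fields in $L^2\cap L^4$. The free semigroups $S_i(\tau)\vec\varphi=e^{\eta_i(1-e^{-\tau})\Delta}[e^{\tau/2}\vec\varphi(e^{\tau/2}\cdot)]$ satisfy
$$\|S_i(\tau)\|_{Y\to Y}\leq Ce^{-\tau/4}\quad(\tau\geq0),\qquad\|S_i(\tau)\mathbb P\div\|_{L^2\to Y}\leq C\tau^{-7/8}\quad(0<\tau\leq1).$$
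The maps $\mathcal B_i:Y\to L^2$ are bounded. Duhamel's formula thus defines the semigroups $T_i(\tau)$ of (\ref{Eqphi}) with $\mathcal Q_i=0$, and they satisfy the second bound as well.

For $\tau>0$ the operator $S_i(\tau)\mathbb P\div\mathcal B_i$ is compact on $Y$, as one sees by approximating $\vu$ in $L^4$ by test fields. Hence $T_i(\tau)-S_i(\tau)$ is compact, and the essential growth bound of $T_i$ is at most $-\frac14$. By \cite[Chapter V, Section 3]{EN}, the spectrum of the generator in $\{\Re\lambda>0\}$ consists of finitely many eigenvalues of finite multiplicity.

We choose $\delta_1\in\,]0,\frac18[$. We take $\delta_2\in\,]N+1,N+2[$ if $\vB_0=0$, and $\delta_2=\delta_1$ otherwise. In all cases we avoid the real parts of these eigenvalues. Let $\Pi_i$ be the spectral projection for $\{\Re\lambda>\delta_i\}$. It has finite rank and preserves real fields. Put
$$\mathcal G_i(\tau)=T_i(\tau)(1-\Pi_i)\mathbb P\div\quad(\tau>0),\qquad\mathcal G_i(\tau)=-T_i(\tau)\Pi_i\mathbb P\div\quad(\tau<0).$$
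For some $c>0$ we have
\begin{equation}\label{Green}
\|\mathcal G_i(\tau)\|_{L^2\to Y}\leq C(1+|\tau|^{-7/8})e^{\delta_i\tau-c|\tau|}.
\end{equation}
The generator of $T_2$ is $\mathcal L_{\vu}$, and the eigenfunction of Theorem \ref{TeoDynamo} belongs to $Y$. So the range of $\Pi_2$ contains a real field $\vb_*\neq0$.\\

\noindent\emph{b) The fixed point.} For $\kappa\in[-1,1]$ and $\tau\leq\tau_0\leq0$ we solve
\begin{equation}\label{LP}
\begin{split}
\vec\varphi_1(\tau)&=-\int_{-\infty}^{\tau_0}\mathcal G_1(\tau-\tau')\mathcal Q_1(\tau')\,d\tau',\\
\vec\varphi_2(\tau)&=\kappa\,T_2(\tau-\tau_0)\vb_*-\int_{-\infty}^{\tau_0}\mathcal G_2(\tau-\tau')\mathcal Q_2(\tau')\,d\tau',
\end{split}
\end{equation}
among continuous functions, with the norm $\|\varphi\|=\max_i\sup_{\tau\leq\tau_0}e^{-\delta_i(\tau-\tau_0)}\|\vec\varphi_i(\tau)\|_Y$. For $\|\varphi\|\leq1$ we have
$$\|\mathcal Q_i(\tau)\|_{L^2}\leq Ce^{\delta_i(\tau-\tau_0)}\big(e^{\tau_0/8}+\|\varphi\|^2\big).$$
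When $\vB_0=0$ we use here that $\vec h_2=0$, so that every term of $\mathcal Q_2$ contains $\vec\varphi_2$. In the same way, (\ref{Green}) shows that on a ball of radius $\epsilon_0$ the right-hand side of (\ref{LP}) has Lipschitz constant at most $C(e^{\tau_0/8}+\epsilon_0)$. We choose $\epsilon_0$ small, and then $e^{\tau_0}$ and $\|\vb_*\|_Y$ small. The contraction principle gives a solution of (\ref{LP}) for each $\kappa\in[-1,1]$. It is a mild solution of (\ref{Eqphi}), and
\begin{equation}\label{Distinct}
\Pi_2\vec\varphi_2(\tau_0)=\kappa\,\vb_* .
\end{equation}

\noindent\emph{c) Return to the original variables.} Let $T=e^{\tau_0}$. The fields $t^{-1/2}\vec\varphi_i(\log t,\cdot/\sqrt t)$ tend to $0$ in $L^2$ as $t\to0$. Adding the integral identity of Definition \ref{DefSS} to Duhamel's formula for these fields, we see that $(\vU,\vB)$ is a mild solution of (\ref{MHD}) on $[0,T]$ with data $(\vU_0,\vB_0)$. It satisfies
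$$\|\vU(t)\|_{L^4}+\|\vB(t)\|_{L^4}\leq Ct^{-1/8}.$$
All the quadratic tensors, and the pressure, therefore belong to $L^2(]0,T[\times\R)$. The data belong to $L^2$, so the linear theory of the heat equation gives $\vU,\vB\in\mathcal C([0,T],L^2)\cap L^2_tH^1_x$, with time derivatives in $L^2_tH^{-1}_x$. Testing the equations with $(\vU,\vB)$ gives equality in (\ref{Energy}).

A mild solution in $L^4$ is smooth for $t>0$, so $M=0$ on $]0,T[\times\R$. In similarity variables the solution is bounded in $L^4$, hence in $L^\infty$ by the same smoothing. This gives \emph{1)} and the bounds on $\vU$ in \emph{2)}. By (\ref{Distinct}) the fields $\vB^\kappa(T)$ are pairwise distinct.

Suppose now that $\vB_0=0$. Then $\vec\varphi_2$ solves a linear parabolic equation whose perturbation terms have bounded coefficients. So $\|\vec\varphi_2(\tau)\|_{L^\infty}\leq C\|\vec\varphi_2(\tau-1)\|_{Y}\leq Ce^{\delta_2\tau}$, which completes \emph{2)}. For $\kappa=0$ the iteration preserves the condition $\vec\varphi_2=0$, so $\vB^0=0$. For $\kappa\neq0$ we have $\vB^\kappa(T)\neq0$. If $\vB^\kappa$ vanished at some time $t\in\,]0,T[$, it would vanish on $[t,T]$, since $\vU^\kappa$ is bounded there. This proves \emph{3)}.

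Finally, we continue each solution after the time $T$ by a suitable Leray solution issued from $(\vU^\kappa(T),\vB^\kappa(T))$. Such a solution is provided by Leray's regularization, see \cite{HX}. The resulting solution is strongly continuous in $L^2$ at $t=T$. Hence (\ref{Energy}) holds for all times and $M\geq0$ on $]0,\infty[\times\R$.\hfill$\blacksquare$

\section*{Appendix}
{\bf Proof of Lemma \ref{LemCC}.} We have $\mu\neq0$ because $\ell\neq0$. By a diagonal argument on a countable dense set, a subsequence of $K_n$ converges strongly to a compact operator $K$. Then $\ell\circ K=\mu^{-1}\ell$, so $\mu^{-1}$ is an isolated eigenvalue of $K$. Let $D$ be a closed disc centered at $\mu^{-1}$ which contains neither $0$ nor any other eigenvalue of $K$.

There is $c>0$ such that $\|(z-K_n)f\|\geq c\|f\|$ for all $z\in\partial D$ and all large $n$. Otherwise there would be unit vectors $f_n$ and points $z_n\in\partial D$ with $z_nf_n-K_nf_n\to0$. By the compactness hypothesis, a subsequence of $f_n$ would converge to an eigenvector of $K$ with eigenvalue on $\partial D$.

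Suppose that $K_n$ has no eigenvalue in $D$ for infinitely many $n$. The maximum principle for $(z-K_n)^{-1}$ then extends the previous bound to $z=\mu^{-1}$. In the limit $\mu^{-1}-K$ is injective, which is a contradiction. Since $D$ can be taken arbitrarily small, the lemma follows.\hfill$\blacksquare$\\

\noindent{\bf Proof of Lemma \ref{LemLions}.} Write $\mathfrak b(f,\phi)=\langle f,A\phi\rangle$ with $A:X_0\to X$ linear. Then $\|A\phi\|\geq c\|\phi\|$. So $A\phi\mapsto\ell(\phi)$ is a linear form of norm at most $\|\ell\|/c$ on the range of $A$. We let $f$ be its Riesz representative in the closure of this range.\hfill$\blacksquare$

\end{document}
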